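\documentclass[a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{problem*}{Problem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}

\begin{document}
\title{Growth of properly discontinuous affine groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
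We prove a sharp upper bound on the growth of the linear part of an arbitrary properly discontinuous affine group. Modulo the solvable radical, the number of elements with given singular values $\sigma_1,\dots,\sigma_n$ is at most a constant times $\prod_i\max(1,\sigma_i^{-1})$. Nothing is assumed about the Zariski closure, and the bound extends to Tomanov's polynomial actions. We show that every counterexample to the Auslander conjecture would attain this bound, up to a polynomial factor, after passing to its quotient by the radical. We also bound the cohomological dimension of that quotient in terms of the nonzero weights alone. For compact complete flat pseudo-Riemannian manifolds of index~$q$ the bound is $q(q+2)$, in every dimension. The Auslander conjecture itself is not settled here.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

A group of affine transformations of $\RR^n$ is \emph{crystallographic} if it acts properly discontinuously and cocompactly. The Auslander conjecture \cite{Aus} predicts that such a group is virtually solvable. Milnor \cite{Mil} asked whether cocompactness could be dropped, and Margulis \cite{Mar} showed that it cannot. The conjecture was proved for $n=3$ by Fried and Goldman \cite{FG}, for $n\le5$ by Tomanov \cite{Tom}, and for $n\le6$ by Abels, Margulis and Soifer \cite{AMS20}. It also holds for linear parts in $\mathrm O(p,1)$ \cite{GK} or $\mathrm O(p,2)$ \cite{AMS05}, and when the simple factors of the Zariski closure have real rank at most one \cite{Tom}.

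Most work on proper actions in higher dimensions sorts them by the Zariski closure of the linear part, and takes this closure to be semisimple. Smilga gave a condition on a representation that guarantees a proper action with Zariski-dense linear part \cite{Smi1}. He also proved a partial converse \cite{Smi2}, extending a theorem of \cite{AMS02}. Such criteria do not distinguish between two linear groups with the same closure. Moreover, the closure of a crystallographic group need not have reductive linear part. This leads to the following question.

\begin{problem*}
What does properness of an affine action imply about the linear group itself, when nothing is known about its Zariski closure? What does cocompactness add?
\end{problem*}

We answer both questions at the level of exponential growth. Properness gives an upper bound, and cocompactness gives the matching lower bound.

This falls short of the Auslander conjecture: we determine the growth rate of a counterexample, but we do not show that this rate is impossible. We do obtain the conjecture for a family of groups of arbitrary rank with arbitrary unipotent radical (Corollary~\ref{cor:tall}), and a weak form of it in general (Corollary~\ref{cor:vcd}).

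\subsection{Basic notations}

Let $G$ be the group of real points of a Zariski-connected linear algebraic group. Write $G=R\ltimes U$, with $R$ reductive and $U$ the unipotent radical. We denote by:
\begin{itemize}
\item $s\colon G\to R$ the projection;
\item $S$ the image of $R$ in its adjoint representation, and $\pi\colon G\to S$ the natural map. Its kernel contains the solvable radical $\Rad(G)$ with finite index.
\end{itemize}
We let $G$ act faithfully on a space $X$ of one of two kinds:
\begin{enumerate}[label=(\alph*)]
\item an affine space, with an algebraic action by affine transformations;
\item a quotient $G/H$, where $H$ is an algebraic subgroup containing $R$.
\end{enumerate}
The second kind is the setting of Tomanov's generalization of the Auslander conjecture \cite{Tom}. In both cases $R$ fixes a point $o\in X$. We set $V:=T_oX$ and $n:=\dim V$. In case (a), the action of $s(g)$ on $V$ is the semisimplified linear part of~$g$.

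We choose in $R$ the following standard objects:
\begin{itemize}
\item a maximal compact subgroup $K$ and a compatible Cartan subspace $\fa$, which includes the split part of the center. We give $\fa$ a Euclidean norm invariant under the Weyl group, and set $r:=\dim\fa$;
\item a set $\Pi$ of simple restricted roots, the closed Weyl chamber $\fa^+$, the unipotent subgroups $N^\pm$, and the minimal parabolic subgroup $P\supset N^+$;
\item the element $Z$ of the semisimple part of $\fa$ such that $\alpha(Z)=1$ for all $\alpha\in\Pi$.
\end{itemize}
For $g\in G$, the \emph{Cartan projection} $\mu(g)\in\fa^+$ is defined by $s(g)\in Ke^{\mu(g)}K$.

We give $V$ a $K$-invariant Euclidean structure for which $\fa$ acts symmetrically. Let $\lambda_1,\dots,\lambda_n\in\fa^*$ be the weights of $V$, with multiplicity. The singular values of $s(g)$ on $V$ are then the numbers $e^{\lambda_i(\mu(g))}$. We set
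\[
\Lambda^\pm(\mu):=\sum_{i=1}^n\max\bigl(0,\pm\lambda_i(\mu)\bigr),\qquad
b:=\sum_{i=1}^n|\lambda_i(Z)|.
\]
If the action preserves volume, then $\Lambda^+=\Lambda^-$. This is the function $\rho_V$ of Benoist and Kobayashi \cite{BK}.

\subsection{Statement of main result}

Let $\Gamma\subset G$ be a Zariski-dense subgroup acting properly discontinuously on $X$. Every properly discontinuous affine group has a subgroup of finite index of this form. For $\mu\in\fa^+$, we count its elements modulo the radical:
\[
\mathcal N(\mu):=\#\bigl\{\pi(\gamma)\ \big|\ \gamma\in\Gamma,\ \|\mu(\gamma)-\mu\|\le1\bigr\}.
\]

\begin{mainthm}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item There is a constant $C$ such that, for every $\mu\in\fa^+$,
\[
\mathcal N(\mu)\le C\exp\min\bigl(\Lambda^+(\mu),\Lambda^-(\mu)\bigr).
\]
\item Suppose that $\Gamma\cap\Rad(G)$ is finite, that $n>0$ and that $\Gamma\backslash X$ is compact. Then
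\[
\sum_{\gamma\in\Gamma}e^{-\Lambda^-(\mu(\gamma))}=\infty,
\]
and there are arbitrarily large $\mu\in\fa^+$ with $\mathcal N(\mu)\ge\|\mu\|^{-r-1}e^{\Lambda^-(\mu)}$.
\item Suppose that $\Gamma\cap\Rad(G)$ is finite. Then the asymptotic dimension of $\Gamma$ satisfies
\[
\asdim\Gamma\le r+b.
\]
\end{enumerate}
\end{mainthm}

Here are some comments on the statement.
\begin{itemize}
\item The bound (i) is sharp. By Drumm's theorem \cite{Dru}, a free lattice in $\SO^+(2,1)$ is the linear part of a proper action on $\RR^3$. For this group $\mathcal N(\mu)$ is comparable to $e^{\Lambda^-(\mu)}$ when $\mu$ is large. Products give examples in every rank.
\item For crystallographic groups, the hypothesis on $\Gamma\cap\Rad(G)$ costs nothing. A reduction due to Tomanov, recalled in Proposition~\ref{prop:tomanov}, arranges it at the price of passing from case (a) to case (b).
\item In the volume-preserving case, (i) and (ii) say that the series $\sum_\gamma e^{-t\Lambda^-(\mu(\gamma))}$ of a counterexample to the Auslander conjecture has critical exponent exactly~$1$ after this reduction, and diverges there.
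\end{itemize}

The previously available bound on the dimension of such a counterexample is the dimension of the symmetric space of $S$ \cite{Tom}. Part (iii) replaces it by a quantity that depends only on the rank and the nonzero weights.

\begin{corollary}\label{cor:vcd}
Let $\Gamma$ be an affine crystallographic group whose Zariski closure $G$ is Zariski-connected. Let $h$ be the number of indices $i$ with $\lambda_i\ne0$, and let $\Delta:=\Gamma\cap\Rad(G)$. Then
\[
\vcd(\Gamma/\Delta)\le\tfrac14h(h+6).
\]
If the linear part of $\Gamma$ lies in $\mathrm O(p,q)$, then $\vcd(\Gamma/\Delta)\le q(q+2)$ for every $p$.
\end{corollary}

The Auslander conjecture asserts that the left-hand side is zero. For an irreducible summand $W$ of the $R$-module $V$, let $r(W)$ be the real rank of the image of $R$ in $\GL(W)$. Let $b(W)$ be the sum of the absolute values of the eigenvalues of $Z$ on~$W$.

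\begin{corollary}\label{cor:tall}
Suppose that $\Gamma\backslash X$ is compact, and that every irreducible summand $W$ of $V$ satisfies $\dim W>r(W)+b(W)$. Then $\Gamma$ is virtually solvable.
\end{corollary}

The inequality holds when $R$ acts on $W$ through a compact group. It also holds for the standard representations of $\SO(p,q)$, $\mathrm{SU}(p,q)$ and $\mathrm{Sp}(p,q)$ when $p>q(q+1)$. Any number of such summands may occur, and the unipotent radical may link them in any way.

\subsection{Strategy of the proof}

In Section~\ref{sec:red}, we put the action in triangular form.

Part (i) is a packing argument. In Section~\ref{sec:free}, we take the elements counted by $\mathcal N(\mu)$, discard all but a fixed proportion, and multiply each of them by one auxiliary element. The result generates a free semigroup whose linear parts can be triangularized along every word. The auxiliary elements come from Abels, Margulis and Soifer \cite{AMS95} and Benoist \cite{Ben}. Their use for counting follows Quint's generic products \cite{Qui}.

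In Section~\ref{sec:traj}, we show that a word of length $k$ moves a fixed ball to a set that meets a ball of radius $O(D^k)$ in volume at least $e^{-k(\Lambda^-(\mu)+O(1))}$. The essential point is that the rate $D$ depends neither on $\mu$ nor on the translation and unipotent parts of the letters. Those parts only affect constants, which disappear as $k\to\infty$. This is why the unipotent radical does no harm.

By properness, the sets just described have bounded overlap, and (i) follows in Section~\ref{sec:proof}. The mechanism is that of the Margulis--Ruelle entropy inequality \cite{Rue}. Part (ii) is the corresponding covering argument.

In Section~\ref{sec:dim}, we fiber $\Gamma$ over $\fa$ by the Iwasawa projection, as in the standard computation of the asymptotic dimension of Lie groups (see \cite{BD}). By (i), the fibers have polynomial growth of degree at most~$b$. A theorem of Papasoglu \cite{Pap} then gives~(iii).

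\section{Reduction to triangular actions}\label{sec:red}

\begin{lemma}\label{lem:tri}
There are a decomposition $V=V_1\oplus\dots\oplus V_m$ into $R$-modules, an integer $d\ge1$ and an $R$-equivariant identification of $X$ with $V$ such that
\begin{equation}\label{eq:tri}
(gx)_i=s(g)x_i+p_{g,i}(x_1,\dots,x_{i-1})
\end{equation}
for all $g\in G$. Here each $p_{g,i}$ is a polynomial map of degree at most $d$.
\end{lemma}

\begin{proof}
In case (a), take $o$ as the origin. Choose a composition series of $V$ under the linear part of $G$, and split it $R$-equivariantly, so that each $V_i\oplus\dots\oplus V_m$ is a submodule. The group $U$ acts trivially on the irreducible quotients. This gives \eqref{eq:tri} with $d=1$.

In case (b), we have $X=U/U_H$ with $U_H:=U\cap H$. Let $U=U_1\supset U_2\supset\cdots$ be the lower central series. Let $V_i$ be an $R$-invariant complement of $\fu_{i+1}+(\fu_i\cap\fu_H)$ in $\fu_i$, and set $X_i:=U/U_{i+1}U_H$.

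The fibers of $X_i\to X_{i-1}$ are the orbits of $U_i/U_{i+1}$. This group is central in $U/U_{i+1}$, so all points have the same stabilizer in it. Therefore $V_i$ acts simply transitively on each fiber, and this action commutes with $U$. By induction,
\[
(x_1,\dots,x_m)\mapsto\exp(x_m)\cdots\exp(x_1)\,o
\]
is an $R$-equivariant bijection. In these coordinates, an element of $U$ adds to $x_i$ a function of $x_1,\dots,x_{i-1}$. By the Baker--Campbell--Hausdorff formula, these functions are polynomials of bounded degree.
\end{proof}

From now on we identify $X$ with $V$. We choose the Euclidean structure so that the $V_i$ are orthogonal, and write $\vol$ for Lebesgue measure. Since $G$ acts faithfully on $X$, the group $R$ acts faithfully on~$V$.

\begin{lemma}\label{lem:discrete}
The group $\pi(\Gamma)$ is discrete in $S$.
\end{lemma}

\begin{proof}
The group $\Gamma$ is discrete in $G$, because it acts properly. By a theorem of Auslander \cite[Theorem~8.24]{Rag}, the closure of the image of a discrete group modulo a closed connected solvable normal subgroup has solvable identity component. So the closure of $\pi(\Gamma)$ has a solvable Lie algebra. This algebra is normalized by $\Gamma$, hence by $G$. It is thus a solvable ideal in a semisimple Lie algebra, and is zero.
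\end{proof}

The next result is needed only for the corollaries.

\begin{proposition}[Tomanov]\label{prop:tomanov}
Suppose that $\Gamma\backslash X$ is compact, and let $\Delta:=\Gamma\cap\Rad(G)$. Then $\Gamma/\Delta$ acts properly discontinuously and cocompactly on a space $X'=G'/H'$ of kind~(b). The action has finite kernel, and its image is Zariski-dense in $G'$ and meets $\Rad(G')$ in a finite group. The group $G'$ is an algebraic quotient of $G$, and the tangent space $V'$ of $X'$ is a quotient of the $R$-module~$V$.
\end{proposition}

\begin{proof}
By \cite[Proposition~2.1]{Tom}, the group $U$ acts transitively on $X$, so we are in case~(b). By \cite[Proposition~2.3]{Tom}, the group $\Gamma/\Delta$ acts properly discontinuously and cocompactly on the space $X'$ of orbits of the Zariski closure of $\Delta$. We let $G'$ be the algebraic quotient of $G$ that acts faithfully on~$X'$.

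The kernel of the action of $\Gamma/\Delta$ is finite by properness. Every virtually solvable normal subgroup of $\Gamma$ has a subgroup of finite index in $\Rad(G)$, by Zariski density. Hence the image of $\Gamma$ meets $\Rad(G')$ in a finite group.
\end{proof}

\section{Construction of a free semigroup}\label{sec:free}

In this section and the next, a constant or a compact set is called \emph{uniform} if it depends only on $\Gamma$ and on the choices made so far. In particular, it must not depend on the vector $\mu$ at which we estimate $\mathcal N$.

\subsection{Auxiliary elements}

For $\theta\subset\Pi$, let $P_\theta\supset P$ be the parabolic subgroup whose Levi factor has simple roots $\Pi\setminus\theta$. Let $N_\theta^-$ be the unipotent radical of the opposite parabolic subgroup. Multiplication identifies $N_\theta^-\times P_\theta$ with a Zariski-open subset of $R$, and this subset contains $N^-P$.

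Let $(\kappa_1,\kappa_2)\in K\times K$. Since $s(\Gamma)$ is Zariski-dense in $R$, there is $f\in\Gamma$ with $\kappa_2s(f)\kappa_1\in N^-P$. This is an open condition on $(\kappa_1,\kappa_2)$. By compactness, we obtain:
\begin{itemize}
\item a finite cover of $K\times K$ by compact boxes $O_1\times O_2$;
\item for each box, an element $f\in\Gamma$;
\item a compact set $\Omega\subset N^-P$ that contains $O_2\,s(f)\,O_1$ for every box.
\end{itemize}

Choose a compact neighborhood $B_R$ of the identity in $R$ with $\Omega B_R\subset N^-P$. For every $\theta$, each element of $\Omega B_R$ is a product $\nu p$ with $\nu\in N_\theta^-$ and $p\in P_\theta$. Both factors stay in uniform compact sets.

Every root of $N_\theta^-$ is the negative of a sum of simple roots, at least one of which lies in~$\theta$. So there is a uniform $t>0$ with the following property. For every $\theta$ and all the elements $\nu$ above,
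\begin{equation}\label{eq:contract}
e^{\mu'}\nu e^{-\mu'}\in B_R
\quad\text{if $\mu'\in\fa^+$ and $\alpha(\mu')\ge t$ for all $\alpha\in\theta$.}
\end{equation}

Now fix $\mu\in\fa^+$, and set
\[
\theta:=\{\alpha\in\Pi\mid\alpha(\mu)\ge t+\|\alpha\|\}.
\]
Let $\bar\mu\in\fa^+$ be the vector with the same central component as $\mu$, such that $\alpha(\bar\mu)=\alpha(\mu)$ for $\alpha\in\theta$ and $\alpha(\bar\mu)=0$ for the other simple roots. Then $\|\mu-\bar\mu\|$ is uniformly bounded, and $e^{\bar\mu}$ centralizes the Levi factor of~$P_\theta$.

\subsection{Triangularization along a word}

Choose $\mathcal N(\mu)$ elements $\gamma\in\Gamma$ with distinct images in $S$ and with $\|\mu(\gamma)-\mu\|\le1$. For each of them, fix a decomposition
\[
s(\gamma)=k_1(\gamma)e^{\mu(\gamma)}k_2(\gamma).
\]
For a uniform proportion of these elements, the pairs $(k_1(\gamma),k_2(\gamma))$ lie in the same box $O_1\times O_2$. Call this set of elements $A_0$. Let $f$ be the element attached to the box, and fix $g_0\in O_1$.

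\begin{lemma}\label{lem:frames}
For every sequence $\gamma_1,\dots,\gamma_k\in A_0$, there are elements $g_1,\dots,g_k\in KB_R$, and elements $c_1,\dots,c_k$ of a uniform compact subset of $P_\theta$, such that
\begin{equation}\label{eq:frames}
s(\gamma_jf)\,g_{j-1}=g_j\,e^{\bar\mu}c_j\qquad(1\le j\le k).
\end{equation}
\end{lemma}

\begin{proof}
We construct $g_j\in O_1B_R$ by induction. Since $g_{j-1}\in O_1B_R$, we can write
\[
k_2(\gamma_j)\,s(f)\,g_{j-1}=\nu p\in\Omega B_R,
\]
with $\nu\in N_\theta^-$ and $p\in P_\theta$. Set
\[
g_j:=k_1(\gamma_j)\,e^{\mu(\gamma_j)}\nu e^{-\mu(\gamma_j)},\qquad
c_j:=e^{\mu(\gamma_j)-\bar\mu}p.
\]
Then \eqref{eq:frames} holds and $c_j$ is uniformly bounded. We have $\alpha(\mu(\gamma_j))\ge t$ for all $\alpha\in\theta$, so \eqref{eq:contract} gives $g_j\in O_1B_R$.
\end{proof}

\begin{proposition}\label{prop:free}
There is a subset $A\subset A_0$, of cardinality at least a uniform multiple of $\mathcal N(\mu)$, such that for each $k$ the $|A|^k$ words
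\[
w=(\gamma_kf)\cdots(\gamma_1f),\qquad\gamma_j\in A,
\]
are distinct.
\end{proposition}

\begin{proof}
Suppose that two words $w,w'$ of length $k$ with letters in $A_0$ are equal. We use primes for the objects attached to $w'$. By \eqref{eq:frames}, we have $s(w)g_0\in g_kP_\theta$ and $s(w')g_0\in g_k'P_\theta$. Hence $q:=g_k^{-1}g_k'$ lies in $P_\theta$, and it is uniformly bounded. Applying \eqref{eq:frames} again,
\[
s\bigl((\gamma_kf)^{-1}\gamma_k'f\bigr)
=g_{k-1}\,c_k^{-1}\,\bigl(e^{-\bar\mu}qe^{\bar\mu}\bigr)\,c_k'\,(g_{k-1}')^{-1}.
\]

Conjugation by $e^{-\bar\mu}$ fixes the Levi factor of $P_\theta$ and does not expand its unipotent radical. So the right-hand side is uniformly bounded. By Lemma~\ref{lem:discrete}, the element $\pi(\gamma_k^{-1}\gamma_k')$ lies in a uniform finite set $\Phi$. We may take $\Phi$ symmetric and containing the identity.

Let $A\subset A_0$ be maximal among the subsets such that $\pi(\gamma^{-1}\gamma')\notin\Phi$ for all distinct $\gamma,\gamma'\in A$. Since $\pi$ is injective on $A_0$, we have $|A|\ge|A_0|/|\Phi|$. Two equal words with letters in $A$ have the same leftmost letter. We cancel it and conclude by induction.
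\end{proof}

\section{Construction of trajectories with controlled growth}\label{sec:traj}

We keep $\mu$, $f$ and $A$ as above. The goal of this section is the following estimate.

\begin{proposition}\label{prop:volume}
There are uniform constants $D,M\ge1$, and constants $\rho,c>0$ that may depend on $\mu$ and $A$, with the following property. For every $k$ and every word $w$ of length $k$ as in Proposition~\ref{prop:free},
\[
\vol\bigl(wB(\rho)\cap B(\rho D^k)\bigr)\ge c\,\bigl(M^{-n}e^{-\Lambda^-(\bar\mu)}\bigr)^k.
\]
Here $B(\rho)$ is the ball of radius $\rho$ about the origin of $X=V$.
\end{proposition}

We take for $M\ge1$ a uniform bound on the operator norms of $g_j^{\pm1}$ and $c_j^{\pm1}$ on~$V$. The symbol $C_A$ denotes constants that may depend on $\mu$ and $A$, but not on $w$ or~$k$.

\subsection{Choice of a gap}

For $\tau\ge0$, define
\[
D_1(\tau):=2Me^\tau,\qquad
D_i(\tau):=D_{i-1}(\tau)^d,\qquad
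F(\tau):=\log\bigl(2MD_m(\tau)\bigr).
\]
Note that $F(\tau)>\tau$. Consider the $n+1$ disjoint intervals $(F^l(0),F^{l+1}(0)]$, for $0\le l\le n$. One of them contains none of the numbers $\lambda_i(\bar\mu)$. Call it $(\tau,F(\tau)]$, and write $D_i:=D_i(\tau)$. Since $\tau\le F^n(0)$, all the $D_i$ are bounded by the uniform constant
\[
D:=D_m\bigl(F^n(0)\bigr).
\]

Let $V_i^+$ be the sum of the weight spaces of $V_i$ with $\lambda(\bar\mu)>\tau$, and let $V_i^-$ be the sum of the others. The roots of $P_\theta$ are nonnegative on $\bar\mu$, so $P_\theta$ preserves $V_i^+$. Therefore $T_j:=e^{\bar\mu}c_j$ acts on $V_i^+\oplus V_i^-$ by a matrix
\[
\begin{pmatrix}T_j^+&T_j'\\0&T_j^-\end{pmatrix},
\]
where we omit the index $i$. Its blocks satisfy
\begin{equation}\label{eq:blocks}
\|T_j^-\|\le Me^\tau=\frac{D_1}{2},\qquad
\|(T_j^+)^{-1}\|\le Me^{-F(\tau)}=\frac1{2D_m},\qquad
\|T_j'\|\le C_A.
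\end{equation}

\subsection{A boundary value problem}

Fix a word $w$ of length $k$. A \emph{trajectory} is a sequence $x(0),\dots,x(k)$ in $X$ such that $x(j)=\gamma_jf\cdot x(j-1)$. We set $y(j):=g_j^{-1}x(j)$. By \eqref{eq:tri} and \eqref{eq:frames},
\begin{equation}\label{eq:rec}
y_i(j)=T_j\,y_i(j-1)+q_i(j).
\end{equation}
Here $q_i(j)$ depends only on $y_1(j-1),\dots,y_{i-1}(j-1)$. Since $A$ is finite, we have
\begin{equation}\label{eq:q}
\|q_i(j)\|\le C_A\Bigl(1+\sum_{l<i}\|y_l(j-1)\|\Bigr)^d.
\end{equation}
We write $y_i=y_i^++y_i^-$, and call a trajectory \emph{admissible} if
\[
\|y_i^-(0)\|\le1\quad\text{and}\quad\|y_i^+(k)\|\le1\qquad\text{for all }i.
\]

\begin{lemma}\label{lem:growth}
Every admissible trajectory satisfies $\|y_i(j)\|\le C_AD_i^{\,j}$ for all $i$ and all $0\le j\le k$.
\end{lemma}

\begin{proof}
We argue by induction on $i$. By \eqref{eq:q} and the induction hypothesis, we have $\|q_i(j)\|\le C_AD_i^{\,j}$. For $i=1$ this holds because $q_1(j)$ is bounded.

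The component $y_i^-$ obeys $y_i^-(j)=T_j^-y_i^-(j-1)+q_i^-(j)$. Solving forwards and using \eqref{eq:blocks}, we get
\[
\|y_i^-(j)\|
\le\Bigl(\frac{D_i}2\Bigr)^{j}
+\sum_{l=1}^j\Bigl(\frac{D_i}2\Bigr)^{j-l}C_AD_i^{\,l}
\le C_AD_i^{\,j}.
\]
The component $y_i^+$ obeys
\[
y_i^+(j-1)=(T_j^+)^{-1}\bigl(y_i^+(j)-T_j'y_i^-(j-1)-q_i^+(j)\bigr).
\]
Solving backwards and using $D_i\le D_m$, we get
\[
\|y_i^+(j)\|
\le(2D_m)^{-(k-j)}
+\sum_{l=j+1}^k(2D_m)^{-(l-j)}C_AD_i^{\,l}
\le C_AD_i^{\,j}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:volume}]
By Lemma~\ref{lem:growth}, there is $\rho$, independent of $w$ and $k$, such that every admissible trajectory has $x(0)\in B(\rho)$ and $x(k)\in B(\rho D^k)$. It remains to bound from below the volume of the set $Y$ of values $y(k)$ of admissible trajectories. Indeed, passing from $y(k)$ to $x(k)$ changes volumes by a factor of at most~$M^n$.

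The recursion \eqref{eq:rec} is triangular and invertible. So $y_1(k),\dots,y_{i-1}(k)$ determine the first $i-1$ components of the whole trajectory, and hence all the $q_i(j)$. Once they are fixed, the two admissibility conditions of index $i$ say that:
\begin{itemize}
\item $y_i^+(k)$ lies in the unit ball of $V_i^+$;
\item $y_i^-(k)$ lies in a certain translate of the image of the unit ball of $V_i^-$ under $T_k^-\cdots T_1^-$.
\end{itemize}
By Fubini's theorem, $\vol Y$ is a positive constant times $\prod_{j=1}^k|\det T_j^-|$. The determinants are now taken on $\bigoplus_iV_i^-$. Since $\tau\ge0$,
\[
|\det T_j^-|
\ge M^{-n}\exp\sum_{\lambda_l(\bar\mu)\le\tau}\lambda_l(\bar\mu)
\ge M^{-n}e^{-\Lambda^-(\bar\mu)}.\qedhere
\]
\end{proof}

\section{Proof of the growth bounds}\label{sec:proof}

\begin{proof}[Proof of the Main Theorem, part (i)]
We may assume that $\mathcal N(\mu)>0$. By properness, the number
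\[
L:=\#\{\gamma\in\Gamma\mid\gamma B(\rho)\cap B(\rho)\ne\emptyset\}
\]
is finite. Each point of $X$ lies in at most $L$ of the sets $\gamma B(\rho)$. Summing Proposition~\ref{prop:volume} over the $|A|^k$ distinct words of length $k$, we obtain
\[
|A|^k\,c\,\bigl(M^{-n}e^{-\Lambda^-(\bar\mu)}\bigr)^k\le L\,D^{nk}\vol B(\rho).
\]
The constants $c$, $L$ and $\rho$ do not depend on $k$. Taking $k$-th roots and letting $k\to\infty$ gives
\[
|A|\le(MD)^ne^{\Lambda^-(\bar\mu)}.
\]
Now $|A|$ is at least a uniform multiple of $\mathcal N(\mu)$, and $\|\mu-\bar\mu\|$ is uniformly bounded. Hence $\mathcal N(\mu)\le Ce^{\Lambda^-(\mu)}$.

Let $w_0$ be the longest element of the Weyl group. We have $\mu(\gamma^{-1})=-w_0\mu(\gamma)$, so $\mathcal N(\mu)=\mathcal N(-w_0\mu)$. Since $\Lambda^-(-w_0\mu)=\Lambda^+(\mu)$, the other bound follows.
\end{proof}

\begin{proof}[Proof of the Main Theorem, part (ii)]
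Let $E_T$ be the product of the balls of radius $T$ in $V_1,\dots,V_m$. By cocompactness, there is $T_0$ with $\Gamma E_{T_0}=X$.

Let $\gamma\in\Gamma$, and consider the projection of $\gamma E_{T_0}$ to $V_1\oplus\dots\oplus V_i$. By \eqref{eq:tri}, its fiber over a given point $(x_1,\dots,x_{i-1})$ is either empty or an ellipsoid. The semi-axes of this ellipsoid are the numbers $T_0e^{\lambda(\mu(\gamma))}$, where $\lambda$ runs over the weights of $V_i$. Fubini's theorem gives
\[
\vol(\gamma E_{T_0}\cap E_T)\le2^n\prod_{l=1}^n\min\bigl(T_0e^{\lambda_l(\mu(\gamma))},T\bigr).
\]
We sum over $\gamma$ and divide by $T^n$. For all $T$, we get
\[
2^{-n}\vol E_1\le\sum_{\gamma\in\Gamma}\ \prod_{l=1}^n\min\Bigl(\frac{T_0}{T}e^{\lambda_l(\mu(\gamma))},1\Bigr).
\]

For $T\ge T_0$, the term of index $\gamma$ is at most $e^{-\Lambda^-(\mu(\gamma))}$. It tends to $0$ as $T\to\infty$, because $n>0$. If $\sum_\gamma e^{-\Lambda^-(\mu(\gamma))}$ were finite, dominated convergence would give a contradiction. So this series diverges.

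Finally, choose a maximal $1$-separated subset of $\fa^+$. Since $\pi|_\Gamma$ has finite kernel, the series is at most a constant times the sum of $\mathcal N(\mu)e^{-\Lambda^-(\mu)}$ over this subset. The sum of $\|\mu\|^{-r-1}$ over its nonzero points converges. This gives the last assertion.
\end{proof}

\section{Proof of the dimension bounds}\label{sec:dim}

We give $\Gamma$ a proper left-invariant metric. A \emph{$\sigma$-component} of a subset is a maximal part in which any two points are joined by a chain with steps of length at most~$\sigma$. We use three known results.
\begin{enumerate}[label=(F\arabic*)]
\item \cite[Section~4]{BDLM} Let $a\colon\Gamma\to\RR^r$ send sets of bounded diameter to sets of uniformly bounded diameter. Suppose that for all $\sigma,\sigma'>0$, the preimage of every ball of radius $\sigma'$ is a union of $k+1$ sets whose $\sigma$-components have diameter bounded in terms of $\sigma$ and $\sigma'$ only. Then $\asdim\Gamma\le r+k$.
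\item \cite{Pap}; see also \cite{BY}. Let $\beta<k+1$. Suppose that every ball of radius $\ell\ge1$ in a graph, not necessarily connected, has at most $C\ell^\beta$ vertices. Then the graph has asymptotic dimension at most $k$. In particular, its vertices can be colored with $k+1$ colors so that the connected monochromatic subgraphs have bounded diameter.
\item (See \cite{BD}.) A group acting properly discontinuously and cocompactly on a contractible manifold of dimension $n$ has asymptotic dimension at least~$n$.
\end{enumerate}

\begin{proof}[Proof of the Main Theorem, part (iii)]
Write the Iwasawa decomposition as
\[
s(\gamma)=u(\gamma)\,e^{a(\gamma)}\,k(\gamma),\qquad u(\gamma)\in N^+,\quad a(\gamma)\in\fa,\quad k(\gamma)\in K.
\]
The difference $a(\gamma\delta)-a(\gamma)$ is the $\fa$-component of $k(\gamma)s(\delta)$. It is therefore bounded when $\delta$ ranges over a finite set, as (F1) requires.

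Fix $\sigma,\sigma'>0$. For $a_0\in\fa$, let $Y(a_0)$ be the graph whose vertices are the $\gamma\in\Gamma$ with $\|a(\gamma)-a_0\|\le\sigma'+1$. Two vertices are adjacent when their distance in $\Gamma$ is at most~$\sigma$. We bound the growth of this graph. All the compact sets and constants below are independent of~$a_0$.

For a vertex $\gamma$, put $\hat u(\gamma):=e^{-a_0}u(\gamma)e^{a_0}$. Then $s(\gamma)=e^{a_0}\hat u(\gamma)c(\gamma)$, where $c(\gamma)$ lies in a compact set. Thus
\begin{equation}\label{eq:slab}
s(\gamma^{-1}\gamma')=c(\gamma)^{-1}\,\hat u(\gamma)^{-1}\hat u(\gamma')\,c(\gamma').
\end{equation}
In particular, when $\gamma$ and $\gamma'$ are adjacent, $\hat u(\gamma)^{-1}\hat u(\gamma')$ lies in a compact subset of~$N^+$.

Now suppose that $\gamma$ and $\gamma'$ are at distance at most $\ell=e^t\ge1$ in the graph. Then $\hat u(\gamma)^{-1}\hat u(\gamma')$ is a product of at most $\ell$ elements of that compact set. Every positive root is at least $1$ on $Z$. So conjugation by $e^{-tZ}$ brings each factor within $O(1/\ell)$ of the identity, and the conjugated product is bounded. It follows from \eqref{eq:slab} that
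\[
s(\gamma^{-1}\gamma')\in Q\,e^{tZ}\,Q\,e^{-tZ}\,Q
\]
for some compact set $Q\subset R$.

The function $g\mapsto\Lambda^+(\mu(g))$ is subadditive, since it is the logarithm of the norm of $s(g)$ on the exterior algebra of $V$. Hence
\[
\Lambda^+\bigl(\mu(\gamma^{-1}\gamma')\bigr)\le tb+O(1),
\qquad
\|\mu(\gamma^{-1}\gamma')\|=O(1+t).
\]
We cover the possible Cartan projections by $O((1+t)^r)$ unit balls and apply part (i). Since $\pi|_\Gamma$ has finite kernel, every ball of radius $\ell$ in $Y(a_0)$ has $O\bigl((1+\log\ell)^r\ell^b\bigr)$ vertices.

Apply (F2), with $k=\lfloor b\rfloor$, to the disjoint union of the graphs $Y(a_0)$ for $a_0$ in a countable dense subset of $\fa$. This verifies the hypothesis of (F1), and gives $\asdim\Gamma\le r+b$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vcd}]
Take $X'$ and $V'$ as in Proposition~\ref{prop:tomanov}, and let $r'$ and $b'$ be the corresponding invariants. The group $\Gamma/\Delta$ is finitely generated and linear, hence virtually torsion-free. By (F3) and part (iii),
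\begin{equation}\label{eq:dim}
\vcd(\Gamma/\Delta)=\dim V'\le r'+b'.
\end{equation}
The module $V'$ has at most $h$ nonzero weights. They span the dual of the Cartan subspace, because the action is faithful. So $r'\le h$.

On an irreducible module for the semisimple part, the distinct eigenvalues of $Z$ form an arithmetic progression with difference $1$. Indeed, the module is generated from its highest weight space by the negative simple root spaces. The eigenvalues are symmetric about $0$, with multiplicities, because $w_0Z=-Z$.

Consequently $Z$ has at most $h/2$ positive eigenvalues on $V'$, and the $j$-th smallest of them is at most~$j$. This gives $b'\le\frac h2(\frac h2+1)$, and the first bound follows from \eqref{eq:dim}.

If the linear part lies in $\mathrm O(p,q)$, then $h\le2q$ and $r'\le q$. Hence $r'+b'\le q+q(q+1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tall}]
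Take $V'$ as in Proposition~\ref{prop:tomanov}. It is isomorphic to a direct sum $W_1\oplus\dots\oplus W_l$ of irreducible summands of $V$. We have $r'\le\sum_jr(W_j)$ and $b'=\sum_jb(W_j)$. If $l\ge1$, the hypothesis gives $\dim V'>r'+b'$, which contradicts (F3) and part (iii). So $X'$ is a point and $\Gamma/\Delta$ is finite.
\end{proof}

\begin{remark}
For the standard representation $W$ of $\SO(p,q)$, $\mathrm{SU}(p,q)$ or $\mathrm{Sp}(p,q)$ with $p>q$, put $e=1$, $2$ or $4$ respectively. Then $\dim W=e(p+q)$ and $r(W)=q$. The nonzero eigenvalues of $Z$ are $\pm1,\dots,\pm q$, each with multiplicity $e$, so $b(W)=eq(q+1)$. This justifies the examples given after Corollary~\ref{cor:tall}.
\end{remark}

\begin{remark}
Once part (i) is known, the proof of part (iii) no longer refers to the action on $X$. In the same way, the full Auslander conjecture would follow from a purely linear statement. Let $R\subset\GL(V)$ be reductive, and suppose that $0$ is a weight of $V$. The statement is that an infinite discrete subgroup of $R$ that is Zariski-dense and obeys the bound (i) has virtual cohomological dimension less than $\dim V$. We do not know whether this is true.
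\end{remark}

\end{document}
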